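\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bX}{\mathbf X}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Deformations of rational double points]
{Deformations of rational double points\\ in positive and mixed characteristic}
\author{Claude}
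\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every characteristic $p$, all configurations of
singularities into which a rational double point deforms.
The answer is a single inequality between Artin's coindices and the
$p$-torsion of a quotient of root lattices.
It replaces the subdiagram rule of Du Val and Grothendieck, which fails for
$p=2,3,5$, and it gives the complete adjacency diagram of rational double
points in characteristic $2$.
We also determine the configurations in characteristic zero which specialize
to a given rational double point in characteristic $p$, and obtain a sharp
bound for the torsion divisor classes of a compound Du Val singularity which
vanish on a hyperplane section.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$.
The equations
\begin{align*}
z^2+x^3+y^5+wx^2&=0\qquad(p=5),\\
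z^2+x^3+y^5+wy&=0\qquad(p=3)
\end{align*}
define compound Du Val singularities whose section $w=0$ is a rational double
point of type $E_8$.
Every other section $w=\mathrm{const}$ has two points of type $A_4$ in the
first case, and four points of type $A_2$ in the second.
Over the complex numbers this is forbidden by a classical theorem.

\begin{theorem}[Du Val, Grothendieck; see \cite{DuVal,Slodowy}]\label{classical}
A complex rational double point deforms to a configuration of singularities
$X_1,\dots,X_q$ if and only if the $X_i$ are rational double points and the
disjoint union of their Dynkin diagrams is obtained from the original diagram
by deleting vertices.
\end{theorem}

Hirokado, Ito and Saito \cite{HIS13} and Hirokado \cite{Hirokado16} found
canonical threefold singularities in characteristic $2$ and $3$ which are not
products along their singular curves, contrary to Reid's theorem in
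characteristic zero.
These come from deformations of a rational double point in which the
singularity persists.
We treat here the general question of which singularities can appear together
when a rational double point is deformed.

For $p\le5$ a rational double point is not determined by its root lattice
$\Lambda$.
By Artin \cite{Artin77} there are $m+1$ of them, $X^0,\dots,X^m$, where
$m=m(\Lambda,p)$ is given in Table~\ref{tab:m} and is zero in the cases not
listed. The superscript is called the coindex.
We define the \emph{defect} of $X^r$ by
\[
d(X^r):=m-r .
\]
A \emph{root sublattice} $R\subset\Lambda$ is a sublattice generated by roots.
We put
\[
T(R):=(\Lambda/R)_{\mathrm{tors}},\qquad
t(R):=\dim_{\mathbf F_p}T(R)/pT(R).
\]
Up to the Weyl group, the root sublattices with $T(R)=0$ are those spanned by
subdiagrams, that is, those of Theorem~\ref{classical}.

\begin{table}[ht]
\caption{The maximal coindex $m$, and a root sublattice $\Lambda^\flat$
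with $t(\Lambda^\flat)=m$.}
\label{tab:m}
{\footnotesize
\begin{tabular}{c|cccc|ccc|c}
\hline
$p$ & \multicolumn{4}{c|}{$2$} & \multicolumn{3}{c|}{$3$} & $5$\\
\hline
$\Lambda$ & $D_{2l},\,D_{2l+1}$ & $E_6$ & $E_7$ & $E_8$ & $E_6$ & $E_7$ & $E_8$ & $E_8$\\
$m$ & $l-1$ & $1$ & $3$ & $4$ & $1$ & $1$ & $2$ & $1$\\
$\Lambda^\flat$ & $lD_2=2lA_1$ & $A_5+A_1$ & $7A_1$ & $8A_1$ & $3A_2$ & $A_5+A_2$ & $4A_2$ & $2A_4$\\
\hline
\end{tabular}}
\end{table}

Our main result is the following.

\medskip
\noindent\textbf{Theorem~\ref{main}.}
{\it A rational double point $X$ with root lattice $\Lambda$ deforms in
characteristic $p$ to a configuration of rational double points
$X_1,\dots,X_q$ if and only if the direct sum $R$ of their root lattices has
an embedding in $\Lambda$ such that $T(R)$ is a $p$-group and}
\[
d(X_1)+\dots+d(X_q)+t(R)\ \le\ d(X).
\]

Table~\ref{tab:E8} shows what this says for $E_8$ in maximal rank.
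The case $q=1$ is the adjacency diagram.

\medskip
\noindent\textbf{Corollary~\ref{adjacency}.}
{\it $X$ deforms to $X'$ if and only if either the diagram of $X'$ is a
subdiagram of that of $X$ and $d(X')\le d(X)$, or $X\to X'$ is one of}
\begin{gather*}
E_7^r\to A_7\ \ (p=2,\ r\le2),\qquad E_8^r\to D_8^s\ \ (p=2,\ r\le s\le3),\\
E_8^r\to A_8\ \ (p=3,\ r\le1).
\end{gather*}

\begin{table}[ht]
\caption{All deformations of $E_8^r$ of rank $8$ other than
$E_8^r\to E_8^s$ $(r\le s)$.}
\label{tab:E8}
{\footnotesize
\begin{tabular}{c|l|l|l}
\hline
$p$ & Configuration & $T(R)$ & Condition\\
\hline
$2$ & $D_8^s$,\quad $E_7^s+A_1$ & $\Z/2$ & $r\le s$\\
 & $A_7+A_1$ & $\Z/4$ & $r\le3$\\
 & $D_5^s+A_3$ & $\Z/4$ & $r\le s+2$\\
 & $D_6^s+2A_1$ & $(\Z/2)^2$ & $r\le s$\\
 & $D_4^s+D_4^{s'}$ & $(\Z/2)^2$ & $r\le s+s'$\\
 & $2A_3+2A_1$ & $\Z/4\times\Z/2$ & $r\le2$\\
 & $D_4^s+4A_1$ & $(\Z/2)^3$ & $r\le s$\\
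 & $8A_1$ & $(\Z/2)^4$ & $r=0$\\
\hline
$3$ & $A_8$ & $\Z/3$ & $r\le1$\\
 & $E_6^s+A_2$ & $\Z/3$ & $r\le s$\\
 & $4A_2$ & $(\Z/3)^2$ & $r=0$\\
\hline
$5$ & $2A_4$ & $\Z/5$ & $r=0$\\
\hline
\end{tabular}}
\end{table}

In mixed characteristic more torsion is allowed. Put
\begin{equation}\label{h}
h(X):=\begin{cases}
2d(X)+1&\text{if $X$ is of type $D$},\\
4&\text{if $p=2$ and $X=E_8^2$},\\
d(X)+1&\text{otherwise}.
\end{cases}
\end{equation}

\noindent\textbf{Theorem~\ref{mixed}.}
{\it A configuration of rational double points in characteristic zero
specializes to $X$ if and only if its root lattice $R$ has an embedding in
$\Lambda$ such that $T(R)$ is a $p$-group and $t(R)\le h(X)$.}
\medskip

In the last section we return to threefolds, and show that the defect can be
read off from their class groups (Corollary~\ref{cdv}).

Adjacencies with no counterpart in characteristic zero were observed by Knop
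\cite{Knop} and by Greuel and Kr\"oning \cite{GK}, who obtained many
adjacencies in the course of classifying simple singularities.
To our knowledge neither the full diagram for $p=2$ nor a criterion for
configurations in bad characteristic was known.
Global restrictions on coindices were found by Stadlmayr \cite{Stadlmayr} for
del Pezzo surfaces and by Matsumoto \cite{Matsumoto} for K3 surfaces.

We rely on the simultaneous resolutions of Artin \cite{Artin74} and
Shepherd-Barron \cite{SB}, and on Hirokado's computation \cite{Hirokado19},
which identifies the defect with the dimension of a cohomology group.
The inequality is then the semicontinuity of $H^1(\Omega^1)$ modulo Chern
classes.
For the converse we first realize every configuration on $X^0$, by iterating
the classical construction of blowing up points on a plane cubic
(cf.\ \cite{Pinkham,Looijenga}).
We then intersect the resulting stratum with root divisors. A count of
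dimensions shows that this leads to the rational double point with the
smallest defect allowed by the inequality.

\section{Preliminaries}

Throughout, $X$ is a rational double point over $k$, $Y\to X$ is its minimal
resolution, $E=C_1\cup\dots\cup C_n$ is the exceptional locus, and
$\Lambda=\bigoplus\Z C_i$, with dual lattice $\Lambda^*$.
We write $W$ for the ring of Witt vectors of $k$.

In Artin's list \cite{Artin77}, $X^r$ has an equation $f+g_r=0$ with
coefficients in $\mathbf F_p$, so its name makes sense over any algebraically
closed extension of $k$.
Here $f$ is weighted homogeneous, $g_0=0$, and $g_1,\dots,g_m$ are monomials
whose weights decrease strictly and exceed that of $f$.
The Tjurina number $\tau(X^r)$ decreases strictly with $r$.
By Fedder's criterion, $X$ is $F$-pure if and only if $d(X)=0$
(see \cite[\S2]{LMM}).

\begin{theorem}[Hirokado, \cite{Hirokado19}]\label{hirokado}
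For $S_Y=T_Y(-\log E)$ one has
\[
\dim_kH^1_E(S_Y\otimes\cO_Y(E))=d(X).
\]
\end{theorem}

Since $K_Y$ is trivial, this group is dual to $H^1(Y,S_Y)$, and
$T_Y\cong\Omega^1_Y$.
The exact sequence $0\to S_Y\to T_Y\to\bigoplus\cO_{C_i}(-2)\to0$ gives
\begin{equation}\label{h11}
h^1(Y,\Omega^1_Y)=h^1(Y,T_Y)=n+d(X).
\end{equation}

A \emph{resolved deformation} of $X$ over a henselian local scheme is a
deformation $\cX$ of $X$ with a simultaneous minimal resolution
$\pi:\cY\to\cX$.
We take $\cX$ affine of finite type, with non-smooth locus $\Sigma$ local and
finite over the base, and replace it by an \'etale neighbourhood of $\Sigma$
when needed.
In particular there are line bundles $L_i$ on $\cY$ with
$L_i\cdot C_j=\delta_{ij}$.

For a point $s$ of the base, the geometric fiber $\cX_{\bar s}$ has only
rational double points. The list $\bX_s$ of their types is its
\emph{configuration}.
To an exceptional curve $C\subset\cY_{\bar s}$ we attach
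$\sum_i(L_i\cdot C)C_i\in\Lambda$, which is the cycle to which $C$
specializes.
Specialization preserves intersection numbers, so this identifies the sum of
the root lattices of $\bX_s$ with a root sublattice $R_s\subset\Lambda$.
If $s'$ is a generization of $s$, then $R_{s'}\subset R_s$.

\begin{definition}
We say that $X$ \emph{deforms to $(\bX,R)$ in characteristic $p$}
(resp.\ $0$) if there is a resolved deformation of $X$ over a complete
discrete valuation ring $V$ of characteristic $p$ (resp.\ $0$), with
algebraically closed residue field containing $k$, such that
$(\bX,R)=(\bX_\eta,R_\eta)$ at the generic point $\eta$.
\end{definition}

Every deformation over $V$ can be resolved after a finite extension of $V$,
by Theorem~\ref{res} below.
So the resolution puts no restriction on $\bX$.

Let $N=2\tau(X)$.
A hypersurface singularity with Tjurina number at most $\tau(X)$ is determined
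by its $N$-jet \cite{GK}.
Let $B$ be the affine space over $W$ of polynomials in $x,y,z$ of degree at
most $M$, where $M$ is so large that $N$-jets at any $\tau(X)$ distinct points
can be prescribed arbitrarily.
Over the henselization $B^h$ at the equation of $X$ we have a deformation of
$X$.
By the choice of $M$, it is versal at every geometric point $\bar b$ of $B^h$
for the disjoint union of the germs of the fiber at the points of
$\Sigma_{\bar b}$.

\begin{theorem}[Artin, \cite{Artin74}; Shepherd-Barron, {\cite[\S2]{SB}}]\label{res}
The functor of simultaneous resolutions of this family is an algebraic space.
Its henselization $S$ at the point over the closed point of $B^h$ is formally
smooth over $W$, and is finite and flat over $B^h$.
The loci $H_i=\{s\in S\mid C_i\in R_s\}$, $1\le i\le n$, are divisors which
are smooth and transversal over $W$.
\end{theorem}

\begin{lemma}\label{transitive}
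Let $s\in S$, and write $\bX_s=(X_1,\dots,X_q)$ and $R_s=\bigoplus\Lambda_i$.
The pairs $(\bX_{s'},R_{s'})$, for the generizations $s'$ of $s$ of a given
characteristic, are exactly the pairs $(\bigsqcup\bX_i,\bigoplus R_i)$ such
that each $X_i$ deforms to $(\bX_i,R_i)$ in that characteristic.
\end{lemma}

\begin{proof}
Given $s'$, join it to $s$ by a complete discrete valuation ring with
algebraically closed residue field.
Over this ring $\Sigma$ splits into $q$ local pieces, which give resolved
deformations of the $X_i$.
Conversely, given resolved deformations of the $X_i$, we may enlarge their
bases to a common ring $V$.
By versality the deformations are induced by a map $\Spec V\to B^h$.
Simultaneous resolutions are local along $\Sigma$, so the given resolutions
lift this map to Artin's algebraic space.
As $V$ is strictly henselian, it lifts further to a map $\Spec V\to S$ whose
closed point goes to $s$.
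\end{proof}

Thus $X$ deforms exactly to the pairs $(\bX_s,R_s)$ with $s\in S$, and
deformations can be composed.
The pair $(\bX_s,R_s)$ is constant on a dense open subset of
$\overline{\{s\}}$.
Taking a curve through the closed point which meets this subset, we see that
one can always choose $V=k[[w]]$ in characteristic $p$, and $V$ finite over
$W$ in characteristic $0$.

We write $\codim s$ for the codimension of $s$ in its fiber of
$S\to\Spec W$.
Let $O_X$ be the contact orbit of the equation of $X$ in the jet space
$J=k[x,y,z]/(x,y,z)^{N+1}$, and put
\[
c(X):=\codim_JO_X-3 .
\]
This does not change when $N$ is increased.
The same definition applies in characteristic zero, where $c=\tau=n$.

\begin{lemma}\label{codim}
Let $s\in S$ and $\bX_s=(X_1,\dots,X_q)$.
Then $\codim s\ge\sum c(X_i)$.
Equality holds for some generization of $s$ with the same characteristic,
configuration and lattice.
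\end{lemma}

\begin{proof}
We work over the geometric point of $\Spec W$ under $s$.
Consider the tuples $(b,a_1,\dots,a_q)$, where $b\in B$ and the $a_i$ are
distinct points of $\mathbf A^3$.
Taking the jets of $b$ at the $a_i$ is a smooth map to $J^q$.
Hence the inverse image $P$ of $\prod O_{X_i}$ has pure dimension
$\dim B-\sum c(X_i)$.
It is quasi-finite over $B$, and its image contains the image of $s$.
This proves the inequality.

Join the point of $P$ given by $s$ to a generic point of $P$ by a complete
discrete valuation ring with algebraically closed residue field.
Since $S\to B^h$ is finite and flat, after extending the ring we obtain a
generization $s'$ of $s$ of codimension $\sum c(X_i)$, whose configuration
contains $X_1,\dots,X_q$.
It contains nothing else, because the length of the fibers of $\Sigma$ is
upper semicontinuous.
Finally $R_{s'}\subset R_s$ are isometric, hence equal.
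\end{proof}

The next fact is well known. We include the verification.

\begin{lemma}\label{chain}
For $r<m$, $X^r$ deforms to $X^{r+1}$ in characteristic $p$.
\end{lemma}

\begin{proof}
Consider $F=f+g_r+\lambda g_{r+1}$ at the origin, with $\lambda$
transcendental.
It suffices to show that this is $X^{r+1}$, since any other singular points
can be smoothed by Lemma~\ref{transitive}.
For $r=0$ one rescales the coordinates.

Suppose $g_r=yg_{r+1}$.
This covers type $D$ and the step $E_8^1\to E_8^2$ for $p=2,3$.
Then $F=f+ug_{r+1}$ with a unit $u$, and the difference $e$ between the
weights of $g_{r+1}$ and $f$ is prime to $p$.
Let $\phi_\delta$ multiply each coordinate by $\delta^{\mathrm{weight}}$.
By Hensel's lemma there is a unit power series $\delta$ with
$\delta^e\phi_\delta(u)=1$, and then $\phi_\delta(F)$ is a unit times
$f+g_{r+1}$.

There remain $E_7$ and $E_8$ with $p=2$ and $r+1\in\{m-1,m\}$.
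Terms of higher weight do not change the diagram \cite[\S24]{Lipman}, so $F$
defines some $X^{r'}$.
Rescaling turns $F$ into $f+\mu g_r+g_{r+1}$ with $\mu$ transcendental.
Semicontinuity of $\tau$ gives $r'\ge r+1$.
If $r+1=m-1$, then $F$ has no term $xyz$, so it is not $F$-pure and $r'<m$.
\end{proof}

\section{Configurations in characteristic $p$}

In this section we prove the main theorem, in a form which also prescribes
the embedding of lattices.

\begin{theorem}\label{main}
Let $R=R_1\oplus\dots\oplus R_q\subset\Lambda$ be a root sublattice, written
as the sum of its irreducible components.
Let $\bX=(X_1,\dots,X_q)$, where $X_i$ is a rational double point in
characteristic $p$ with root lattice $R_i$.
Then the following are equivalent.
\begin{itemize}
\item[i)] $X$ deforms to $(\bX,\sigma R)$ in characteristic $p$ for some
isometry $\sigma$ of $\Lambda$.
\item[ii)] $T(R)$ is a $p$-group, and $\sum d(X_i)+t(R)\le d(X)$.
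\end{itemize}
\end{theorem}

We begin with the implication i) $\Rightarrow$ ii).

\begin{proposition}\label{necessary}
Suppose that $X$ deforms to $((X_1,\dots,X_q),R)$ over $V$.
\begin{itemize}
\item[i)] $T(R)$ is a $p$-group.
\item[ii)] If $V$ has characteristic $p$, then $\sum d(X_i)+t(R)\le d(X)$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $V$ has residue field $k$ and that all exceptional curves
of the geometric generic fiber are defined over the fraction field $K$.

i) Let $Z$ be the spectrum of the complete local ring of $\cX$ at the closed
point of $\Sigma$. It is normal of dimension three.
The scheme $\cY\times_\cX Z$ is regular, the fibers of $\pi$ have dimension at
most one, and $R^1\pi_*\cO=0$.
So its Picard group is $\Lambda^*$, by taking degrees on the $C_i$
\cite[\S3.4]{VdB}.
Its exceptional prime divisors are the closures of the exceptional curves of
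the generic fiber. Therefore
\begin{equation}\label{class}
\Cl(Z)=\Lambda^*/R,\qquad \Cl(X)=\Lambda^*/\Lambda,
\end{equation}
and restriction to $X$ is the natural map.

Suppose that $\Lambda/R$ has an element of prime order $\ell\ne p$.
The associated cyclic cover $Z'\to Z$ is the spectrum of a complete local
domain.
The element is trivial in $\Cl(X)$, and the units of $\hat\cO_X$ are $\ell$-th
powers.
So over the punctured spectrum of $X$ the cover splits into $\ell$ disjoint
copies.
But the punctured spectrum of a principal divisor in a complete local domain
of dimension three is connected \cite[XIII, 2.1]{SGA2}, a contradiction.

ii) The $V$-module $H^1(\cY,\Omega^1_{\cY/V})$ is finitely generated, as
$R^1\pi_*\Omega^1_{\cY/V}$ is coherent and supported on $\Sigma$.
Its formation commutes with base change, since there is no $H^2$. Put
\[
Q:=H^1(\cY,\Omega^1_{\cY/V})\Big/\sum_{i=1}^nV\,c_1(L_i).
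\]
On the closed fiber the classes $c_1(L_i)$ are linearly independent, because
their restrictions to $H^1(C_j,\Omega^1_{C_j})=k$ are $\delta_{ij}$.
By \eqref{h11}, $\dim Q\otimes k=d(X)$.

On the geometric generic fiber, $H^1(\Omega^1)$ is the direct sum of the
corresponding groups for the resolutions of the $X_i$.
It has dimension $\rk R+\sum d(X_i)$.
A line bundle on the resolution of a henselian rational singularity is
determined by its degrees on the exceptional curves \cite[\S12]{Lipman}.
So on this fiber the Chern class map on $\Lambda^*=\bigoplus\Z L_i$ factors
through
\[
\Lambda^*/p\Lambda^*\longrightarrow R^*/pR^* .
\]
This map is dual to $R/pR\to\Lambda/p\Lambda$, whose kernel is the group of
elements of $\Lambda/R$ killed by $p$.
Its rank is therefore $\rk R-t(R)$, and the $c_1(L_i)$ span a space of at most
this dimension. Hence
\[
\sum d(X_i)+t(R)\le\dim Q\otimes\bar K\le\dim Q\otimes k=d(X).\qedhere
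\]
\end{proof}

For the converse we need two families, one for each kind of singular
irreducible cubic.

\begin{proposition}\label{model}
Let $G$ be $\mathbf G_a$ over $k$, or $\mathbf G_m$ over $W$.
Let $U$ be the henselization of $\Hom(\Lambda,G)$ at the identity of its fiber
over $k$.
There is a resolved deformation over $U$ of a rational double point $X_G$ with
root lattice $\Lambda$ such that, for every $u\in U$,
\begin{equation}\label{period}
R_u\text{ is generated by the roots of $\Lambda$ in the kernel of $u$}.
\end{equation}
\end{proposition}

\begin{proof}
Let $I=\Z e_0\oplus\dots\oplus\Z e_\nu$ be the Picard lattice of a $\nu$-fold
blow-up of $\mathbf P^2$, where $e_0$ is the class of a line. Put
\[
\beta_0=e_0-e_1-e_2-e_3,\qquad \beta_i=e_i-e_{i+1}\quad(1\le i<\nu).
\]
For $\nu$ large we may identify the $C_i$ with some of the $\beta_j$.
Then $\Lambda$ is a direct summand of $I$.
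We extend each $u\in\Hom(\Lambda,G)$ trivially on a fixed complement.

Let $\Gamma$ be the cuspidal, resp.\ split nodal, curve of arithmetic genus
one, so that $\Pic^0(\Gamma)=G$, and let $o$ be a section of its smooth locus.
Embed $\Gamma$ in $\mathbf P^2$ by $\cO(3o)\otimes u(e_0)$.
Blow up successively, on the strict transforms of $\Gamma$, the smooth points
with classes $\cO(o)\otimes u(e_i)$.
We obtain a smooth family of rational surfaces $P_u$ over $U$, with
$\Gamma\in|-K_{P_u}|$ and $\cO(\alpha)|_\Gamma=u(\alpha)$ for
$\alpha\in\Lambda$.

On the closed fiber all $\beta_j$ are classes of $(-2)$-curves.
By \cite{Artin62}, those in $\Lambda$ contract to a rational double point
$X_G$ on a projective surface.
Let $H\in I$ be the pull-back of a sufficiently ample divisor on that surface.
Then $H^1(\cO(jH))=0$ for all $j\ge0$, so $H$ defines a contraction of the
whole family, compatible with base change.
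The contracted curves on $P_u$ have classes in $\Lambda$, as one sees by
specialization.
They are $(-2)$-curves disjoint from $\Gamma$.
So we have a resolved deformation of $X_G$, and $R_u\subset\ker u$.

Conversely let $\alpha\in\ker u$ be a root of $\Lambda$.
The divisor $K+\alpha$ is not effective, since $H$ is nef and
$H\cdot(K+\alpha)=-H\cdot\Gamma<0$.
By Riemann--Roch, $h^0(-\alpha)=h^1(-\alpha)=h^1(K+\alpha)$.
The sequence
\[
0\to\cO(K+\alpha)\to\cO(\alpha)\to\cO_\Gamma\to0
\]
now shows that $\alpha$ or $-\alpha$ is effective.
As $H\cdot\alpha=0$, all its components are contracted, and $\alpha\in R_u$.
\end{proof}

When $m>0$, let $\Lambda^\flat$ be the root sublattice of Table~\ref{tab:m}.
For type $D$ in standard coordinates, it is spanned by the roots
$\pm\varepsilon_{2i-1}\pm\varepsilon_{2i}$ with $1\le i\le l$.
It has the following properties:
\begin{equation}\label{flat}
\begin{gathered}
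\text{all its components have type $A$},\qquad t(\Lambda^\flat)=m,\\
\text{every root in $\Lambda^\flat+p\Lambda$ lies in $\Lambda^\flat$}.
\end{gathered}
\end{equation}
Indeed, for $\Lambda\ne D_{2l+1}$ the discriminant groups show that
$\Lambda/\Lambda^\flat\cong(\Z/p)^m$.
For $\Lambda=D_{2l+1}$ the saturation of $\Lambda^\flat$ is $D_{2l}$.
A root in $\Lambda^\flat+2\Lambda$ has even coordinate sum on each block
$\{2i-1,2i\}$ and on $\{2l+1\}$, so it lies in $\Lambda^\flat$.

We also recall that the saturation of a root sublattice is a root sublattice.
By \cite{BdS}, the only proper inclusions of irreducible root lattices of
equal rank are
\begin{equation}\label{three}
A_7\subset E_7,\qquad D_8\subset E_8,\qquad A_8\subset E_8,
\end{equation}
of index $2$, $2$ and $3$ respectively.

\begin{proposition}\label{special}
Let $R\subset\Lambda$ be any root sublattice such that $T(R)$ is a $p$-group.
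Then $X^0$ deforms in characteristic $p$ to $(\bX,R)$, where all points of
$\bX$ have coindex $0$.
\end{proposition}

\begin{proof}
We use Proposition~\ref{model} with $G=\mathbf G_a$.
For a subgroup $A\subset\Lambda$, let $u_A\in U$ be the generic point of the
linear subspace $\Hom(\Lambda/A,\mathbf G_a)$.
Its kernel is $A+p\Lambda$.
If $m>0$, then the lattice at $u_{\Lambda^\flat}$ is $\Lambda^\flat$ by
\eqref{period} and \eqref{flat}.
Proposition~\ref{necessary} gives $d(X_G)\ge m$.
So $X_G=X^0$ in all cases.

We claim that, for every $A$, all singular points of the fiber at $u_A$ have
coindex $0$.
Let $X'$ be one of them, with root lattice $\Lambda'$, a component of
$R_{u_A}$.
We may assume $m(\Lambda',p)>0$, so that $\Lambda'$ is not of type $A$.
Put $A'=(\Lambda')^\flat$.
Then $u_{A'}$ is a generization of $u_A$.
It gives a deformation of $X'$ whose lattice is generated by the roots in
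$\Lambda'\cap(A'+p\Lambda)$.
If $\Lambda'$ is primitive in $\Lambda$, this intersection is $A'+p\Lambda'$.
Otherwise $\Lambda'=D_8$, $\Lambda=E_8$ and $p=2$ by \eqref{three}; then
$A'=8A_1$ contains $2\Lambda$, because
$\Lambda\subset(A')^*=\frac12A'$.
In both cases the lattice of the deformation is $A'$, by \eqref{flat}.
Proposition~\ref{necessary} gives $d(X')\ge m(\Lambda',p)$, as claimed.

We now use induction on the number of roots of $\Lambda$.
We may assume $R\ne\Lambda$.
Since $T(R)$ is a $p$-group, $R+p\Lambda\ne\Lambda$.
So the lattice $\bigoplus\Lambda_i$ at $u_R$ contains $R$ and is different
from $\Lambda$.
We have $R=\bigoplus(R\cap\Lambda_i)$, and $\Lambda_i/(R\cap\Lambda_i)$ is a
subgroup of $\Lambda/R$.
By the claim, the induction hypothesis applies to each singular point of the
fiber at $u_R$.
We conclude by Lemma~\ref{transitive}.
\end{proof}

The next lemma moves a deformation from $X^0$ to a less special singularity.

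\begin{lemma}\label{cut}
Suppose that $X$ deforms to $((X_1,\dots,X_q),R)$ in characteristic $p$.
Then there is a rational double point $X'$, with root lattice identified with
$\Lambda$, which deforms to the same pair in characteristic $p$ and satisfies
\[
c(X')\le\sum c(X_i)+n-\rk R+t(R).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{codim} the pair occurs at a point $s\in S$ of characteristic $p$
with $\codim s=\sum c(X_i)$.
The vector space $\Lambda/(R+p\Lambda)$ has dimension $e=n-\rk R+t(R)$.
After renumbering, $C_1,\dots,C_e$ form a basis of it. The set
\[
\overline{\{s\}}\cap H_1\cap\dots\cap H_e
\]
contains the closed point of $S$. Let $s_0$ be one of its generic points.
By Krull's theorem $\codim s_0\le\codim s+e$.

The lattice $R_{s_0}$ contains $R$ and $C_1,\dots,C_e$, so
$R_{s_0}+p\Lambda=\Lambda$.
Thus $\Lambda/R_{s_0}$ is finite of order prime to $p$, and it vanishes by
Proposition~\ref{necessary}~i).
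The fiber at $s_0$ therefore has a single singular point $X'$, with root
lattice $\Lambda$.
We have $c(X')\le\codim s_0$ by Lemma~\ref{codim}.
Since $s$ is a generization of $s_0$, $X'$ deforms to $(\bX_s,R_s)$.
\end{proof}

\begin{proposition}\label{c}
One has $c(X)=n+d(X)$.
Hence, in a versal deformation over $k$, the locus with configuration
$(X_1,\dots,X_q)$ is empty or has pure codimension $\sum(n_i+d(X_i))$, where
$n_i$ is the rank of the root lattice of $X_i$.
\end{proposition}

\begin{proof}
Let $X=X^r$.
By Lemma~\ref{codim} there is $s\in S$ of characteristic $p$ with $\bX_s=(X)$
and $\codim s=c(X)$.
It lies on all the $H_i$, so $c(X)\ge n$.
If $r<m$, then $s$ has a proper generization with configuration $(X^{r+1})$,
by Lemmas~\ref{transitive} and~\ref{chain}. Thus
\begin{equation}\label{strict}
c(X^0)>c(X^1)>\dots>c(X^m)\ge n .
\end{equation}

Lemma~\ref{cut}, applied to a smoothing, gives $c(X')\le n$ for some $X'$ with
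root lattice $\Lambda$.
So $c(X^m)=n$.
This settles the case $m=0$, and in particular type $A$.

If $m>0$, we apply Lemma~\ref{cut} to a deformation of $X^0$ with lattice
$\Lambda^\flat$.
By \eqref{flat} and the case of type $A$, it gives $c(X')\le n+m$, where $X'$
has a deformation with lattice $\Lambda^\flat$.
Proposition~\ref{necessary} forces $X'=X^0$.
Together with \eqref{strict} this yields $c(X^r)=n+m-r$.
The last assertion follows from Lemma~\ref{codim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{necessary}, i) implies ii). Assume ii).
By Proposition~\ref{special}, $X^0$ deforms with lattice $R$ to points of
coindex $0$.
By Lemmas~\ref{transitive} and~\ref{chain} it deforms to $(\bX,R)$.
Lemma~\ref{cut} and Proposition~\ref{c} give a rational double point $X'$
which deforms to $(\bX,R)$ and satisfies
\[
n+d(X')\le\rk R+\sum d(X_i)+n-\rk R+t(R)\le n+d(X).
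\]
By Lemma~\ref{chain}, $X$ deforms to $X'$.
Composing the two deformations proves i).
\end{proof}

\begin{corollary}\label{adjacency}
A rational double point $X'$ occurs in a deformation of $X$ in characteristic
$p$ if and only if one of the following holds.
\begin{itemize}
\item[i)] The diagram of $X'$ is a subdiagram of that of $X$, and
$d(X')\le d(X)$.
\item[ii)] $p=2$, and $(X,X')$ is $(E_7^r,A_7)$ with $r\le2$, or
$(E_8^r,D_8^s)$ with $r\le s\le3$.
\item[iii)] $p=3$, and $(X,X')=(E_8^r,A_8)$ with $r\le1$.
\end{itemize}
\end{corollary}

\begin{proof}
By Lemma~\ref{transitive} we may smooth the other singular points and take
$q=1$ in Theorem~\ref{main}.
Primitive embeddings give i).
The others are listed in \eqref{three}, apart from
$A_7\subset E_7\subset E_8$, which adds nothing to i).
They have $t=1$ and give ii) and iii).
\end{proof}

\begin{remarks}
i) For $p=2$ we get $D_a^r\to D_b^s$ exactly when $b\le a$ and
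$\lfloor b/2\rfloor-s\le\lfloor a/2\rfloor-r$.

ii) Propositions~\ref{necessary} and~\ref{special}, with \eqref{flat}, show
that $m$ is the maximum of $t(R)$ over the root sublattices for which $T(R)$
is a $p$-group.
So the length of Artin's list is expressed by the root system alone.

iii) Adding $uv$ to an equation, or $u^2$ when $p\ne2$, does not change its
deformation theory.
Theorem~\ref{main} therefore describes the deformations of the simple
hypersurface singularities of \cite{GK} in all positive dimensions for
$p\ne2$, and in all positive even dimensions for $p=2$.
It does not cover odd dimensions for $p=2$.
\end{remarks}

\section{On mixed characteristic}

In characteristic zero a configuration is determined by its lattice, so we
omit it from the notation. Recall the number $h(X)$ from \eqref{h}.

\begin{theorem}\label{mixed}
Let $R\subset\Lambda$ be a root sublattice.
Then $X$ deforms to $\sigma R$ in characteristic $0$, for some isometry
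$\sigma$ of $\Lambda$, if and only if $T(R)$ is a $p$-group and $t(R)\le h(X)$.
\end{theorem}

We reduce this to Theorem~\ref{main} and the following special case.

\begin{lemma}\label{ordinary}
Suppose that $d(X)=0$ and that the root sublattice $R$ has finite index in
$\Lambda$.
Then $X$ deforms to $R$ in characteristic $0$ if and only if $\Lambda/R$ is a
cyclic $p$-group.
\end{lemma}

\begin{proof}
We use Proposition~\ref{model} with $G=\mathbf G_m$.
On the closed fiber the anticanonical curve $\Gamma$ has a node, so the
$(p-1)$-th power of its equation is a Frobenius splitting, up to a scalar.
Hence $X_G$ is $F$-pure, and $X_G=X$.

The family is a versal deformation of $Y$ over $W$.
Indeed, suppose that a tangent vector $u$ to $U_k$ induces the trivial
deformation of $Y$.
Then each $C_i$ lifts to a relative curve disjoint from $\Gamma$, so $u$ is
trivial on each $C_i$, and $u=0$.
The Kodaira--Spencer map is thus injective.
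It is bijective because $h^1(Y,T_Y)=n$ by \eqref{h11}, and $U$ is formally
smooth over $W$.

Consequently every resolved deformation of $X$ over a finite extension $V$ of
$W$ is, after completion, induced by a homomorphism
$u:\Lambda\to1+\mathfrak m_V$.
Its lattice $R$ is given by \eqref{period}.
If $R$ has finite index, then $u$ is a character of finite order.
By the alcove description of such root subsystems \cite{BdS}, $R$ is conjugate
to the lattice spanned by all vertices but one of the extended Dynkin diagram.
So $\Lambda/R$ is cyclic, and it is a $p$-group by
Proposition~\ref{necessary}.

Conversely, if $\Lambda/R$ is cyclic of order $p^e$, take
$V=W[\zeta_{p^e}]$ and a homomorphism
$u:\Lambda\to\langle\zeta_{p^e}\rangle$ with kernel $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mixed}]
We first show that $R$ occurs, up to isometry, if and only if there is a root
sublattice $R'=\bigoplus R'_j$, with irreducible components $R'_j$, such that
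\begin{equation}\label{twostep}
\begin{gathered}
R\subset R',\qquad T(R')\text{ is a $p$-group},\qquad t(R')\le d(X),\\
\text{each $R'_j/(R\cap R'_j)$ is a finite cyclic $p$-group}.
\end{gathered}
\end{equation}
Given $R'$, Theorem~\ref{main} deforms $X$ in characteristic $p$ to points of
defect $0$ with lattice $\sigma R'$.
Lemmas~\ref{ordinary} and~\ref{transitive} then realize $\sigma R$.

Conversely let $R=R_s$, with $s\in S$ of characteristic $0$.
By Lemma~\ref{codim} we may assume $\codim s=\rk R$.
Let $s_0$ be a generic point of $\overline{\{s\}}\cap S_k$, and put
$R'=R_{s_0}$ and $\bX_{s_0}=(X_j)$.
The codimension of $s_0$ in $S_k$ is $\rk R$, so Proposition~\ref{c} gives
\[
\rk R\ge\rk R'+\sum d(X_j).
\]
Since $R\subset R'$, the ranks are equal and all $d(X_j)$ vanish.
Now \eqref{twostep} follows from Proposition~\ref{necessary} and
Lemma~\ref{ordinary}.

It remains to translate \eqref{twostep}.
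We may assume that $T(R)$ is a nonzero $p$-group.
This excludes type $A$, and type $D$ with $p\ne2$.
Let $\nu$ be the number of components of $R'$ which are not of type $A$.
A lattice of type $A$ has no proper root sublattice of finite index, so
\eqref{twostep} implies
\begin{equation}\label{count}
t(R)\le t(R')+\nu .
\end{equation}

\emph{Type $D$, $p=2$.}
Up to signs of coordinates, a root sublattice is a sum of lattices of type $A$
and of $j$ lattices $D_a$ with $a\ge2$, supported on disjoint blocks of
coordinates.
Its group $T$ is $(\Z/2)^{j-1}$ if $j\ge1$, and is zero if $j=0$.
So $\nu\le t(R')+1$, and \eqref{count} gives $t(R)\le2d(X)+1$.
Conversely, if this holds, then $R$ has at most $2d(X)+2$ blocks of type $D$.
Merging them in pairs gives $R'$ as in \eqref{twostep}.

\emph{Type $E$.}
Here $\nu\le1$ unless $R'=2D_4\subset E_8$.
In that case $T(R')=(\Z/2)^2$, so $p=2$, $d(X)\ge2$, and $t(R)\le4$.
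In both cases \eqref{count} gives $t(R)\le h(X)$.

Conversely suppose $t(R)\le d(X)+1$.
The saturation $\tilde R$ of $R$ is generated by roots, so it has a root
$\alpha\notin R+p\tilde R$.
Then $R'=R+\Z\alpha$ has $t(R')=t(R)-1$ and satisfies \eqref{twostep}.
Finally let $p=2$, $X=E_8^2$ and $t(R)=4$.
The discriminant of $R$ is at least $2^8$, which forces $R=8A_1$.
This sublattice of $E_8$ is unique up to isometry, and we take $R'=2D_4$.
\end{proof}

\begin{remark}
For $p=2$, the theorem says that $4A_1$ specializes to $D_4^1$, and that
$8A_1$ specializes to $D_8^2$ but not to $D_8^3$.
This agrees with the singularities $4D_4^1$ and $2D_8^2$ of the Kummer
surfaces of abelian surfaces of $2$-rank two and one (cf.\ \cite{Katsura}).
\end{remark}

\section{On compound Du Val singularities}

Let $Z=\Spec k[[x,y,z,w]]/(F)$ be a compound Du Val singularity whose section
$w=0$ is $X$. Put
\[
K(Z):=\ker\bigl(\Cl(Z)_{\mathrm{tors}}\to\Cl(X)\bigr).
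\]
In characteristic zero this group vanishes, and every $\mathbf Q$-Cartier
divisorial sheaf on $Z$ is Cohen--Macaulay.

\begin{corollary}\label{cdv}
Let $X_1,\dots,X_q$ be the singularities of the geometric generic fiber of
$w$. Then the following assertions hold.
\begin{itemize}
\item[i)] $K(Z)$ is a finite $p$-group generated by at most
$d(X)-\sum d(X_i)$ elements.
\item[ii)] For every $X$ there is a $Z$ such that $K(Z)$ needs $d(X)$
generators.
In particular, $K(Z)=0$ for all $Z$ with section $X$ if and only if $X$ is
$F$-pure.
\item[iii)] If $D$ is a nonzero class in $K(Z)$, then $\cO_Z(D)$ is not
Cohen--Macaulay.
\end{itemize}
\end{corollary}

\begin{proof}
i) After a finite extension of $k[[w]]$ we get a resolved deformation $Z'$ for
which \eqref{class} holds, so $K(Z')=T(R)$.
The map $Z'\to Z$ is finite and flat, hence $\Cl(Z)\to\Cl(Z')$ is injective.
So $K(Z)\subset T(R)$, and we apply Theorem~\ref{main}.

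ii) We may assume $m>0$.
Remove the simple roots of $\Lambda^\flat$ one at a time.
The torsion remains a $p$-group.
The number $t(R)=\dim\ker(R/pR\to\Lambda/p\Lambda)$ goes from $m$ to $0$ and
drops by at most one at each step.
So some $R$ has $t(R)=d(X)$.
By Theorem~\ref{main} it is realized, up to isometry, with points of defect
$0$.

iii) If $\cO_Z(D)$ were Cohen--Macaulay, its restriction to $X$ would be
reflexive, hence free.
Then $\cO_Z(D)$ would be free by Nakayama's lemma.
\end{proof}

\begin{remark}
Let $\epsilon$ be the $p$-rank of $\Lambda^*/\Lambda$.
The Tjurina numbers in \cite{Artin77} satisfy $\tau(X)=n+2d(X)+\epsilon$.
By Proposition~\ref{c}, the locus in the miniversal deformation of $X$ where
$X$ itself persists has dimension $d(X)+\epsilon$.
In characteristic zero this locus is a point.
Its positive dimension is what leaves room for the non-product singularities
of \cite{HIS13,Hirokado16}.
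\end{remark}

\end{document}
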